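\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{claim}{Claim}
\newenvironment{enui}{\begin{enumerate}[(i)]}{\end{enumerate}}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\CC}{\mathsf C}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\loc}{{\operatorname{loc}}}
\newcommand{\bz}{{\bar z}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\renewcommand{\phi}{\varphi}

\title[The optimal H\"older exponent for the planar Stokes system]{The Optimal H\"older Exponent for the Planar Stokes System and Decay in Plane Elasticity}
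\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Stokes system on a planar domain makes sense for every measurable viscosity tensor whose eigenvalues lie between two positive constants $\lambda<\Lambda$. I prove that its weak solutions are H\"older continuous with exponent $2\sqrt K-\sqrt{4K-3}$, where $K=\Lambda/\lambda$, and that no larger exponent is possible. For plane elasticity the optimal exponent is $\sqrt K-\sqrt{K-1}$ if only the shear stiffness is pinched. If the whole elasticity tensor is pinched, I determine the optimal exponent up to two per cent. It is strictly smaller than the exponent of Piccinini and Spagnolo for scalar equations.
\end{abstract}

\maketitle
\tableofcontents

\section{Motivation and main results}\label{sec:main}

Let $\Omega\subseteq\R^2$ be open, let $0<\lambda<\Lambda$, and put $K:=\Lambda/\lambda$. We write $\Sym$ for the space of symmetric $2\times2$ matrices with the Frobenius product, $\Sym_0$ for the trace-free ones, and $E^\circ$ for the trace-free part of $E\in\Sym$. The strain of a vector field $u$ is $e(u):=\frac12(\nabla u+\nabla u^T)$. Discs $B_r,B_R$ that appear in the same formula are concentric.

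\begin{defi}
A \emph{viscosity} is a measurable map $A$ from $\Omega$ to the self-adjoint endomorphisms of $\Sym_0$, such that
\[\lambda|E|^2\le A(x)E\cdot E\le\Lambda|E|^2,\qquad\forall x\in\Omega,\ E\in\Sym_0.\]
We call $u\in W^{1,2}_\loc(\Omega,\R^2)$ a \emph{solution of the Stokes system} iff there exists $p\in L^2_\loc(\Omega)$ such that, in the sense of distributions,
\begin{equation}\label{eq:stokes}
\dv\big(Ae(u)\big)=\nabla p,\qquad \dv u=0 .
\end{equation}
\end{defi}

In the plane, uniform ellipticity implies H\"older continuity even for systems, by an argument that goes back to C. B. Morrey \cite{Mo}. This leaves the problem of finding the best exponent. For a scalar equation $\dv(a\nabla u)=0$ with symmetric $a$ it was solved in 1972 by L. C. Piccinini and S. Spagnolo \cite{PS}, and the answer is $K^{-1/2}$. Their proof uses that the energy density controls the whole gradient. For \eqref{eq:stokes} it controls neither the vorticity nor the pressure. Weighted estimates for the Stokes system were developed by A. Koshelev \cite{Ko}, and planar flows with measurable viscosity were studied by Z. He and X. Liao \cite{HL}. As far as I know, the optimal exponent has not been found for any $K>1$. The first main result determines it. We define
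\begin{equation}\label{eq:alpha}
\alpha(K):=2\sqrt K-\sqrt{4K-3}.
\end{equation}
This is the solution $\alpha\in(0,1)$ of the equation $3+\alpha^2=4\alpha\sqrt K$.

\begin{thm}[Optimal decay for the Stokes system]\label{thm:stokes}\
\begin{enui}
\item\label{stokes:i} There exists a constant $C$, depending only on $K$, such that every solution $u$ of \eqref{eq:stokes} satisfies
\begin{equation}\label{eq:decay}
\int_{B_r}|\nabla u|^2\le C\Big(\frac rR\Big)^{2\alpha(K)}\int_{B_R}|\nabla u|^2,\qquad\forall\, 0<r\le R,\ \overline{B_R}\subseteq\Omega .
\end{equation}
In particular, $u\in C^{0,\alpha(K)}_\loc(\Omega)$.
\item\label{stokes:ii} There exist a viscosity on $\R^2$ and a nonzero solution of \eqref{eq:stokes} that is positively homogeneous of degree $\alpha(K)$.
\end{enui}
\end{thm}

A nonzero function that is homogeneous of degree $a$ is not H\"older continuous with any exponent above $a$. Hence part (\ref{stokes:i}) is optimal. So is the resulting Liouville theorem: an entire solution with $\int_{B_R}|\nabla u|^2=o(R^{2\alpha(K)})$ is constant. Note that
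\[\tfrac34K^{-1/2}<\alpha(K)<K^{-1/2},\]
and that the lower bound is asymptotically exact as $K\to\infty$. Stokes flows can thus be strictly less regular than solutions of scalar equations with the same ellipticity ratio. The extremal flow has stream function $r^{1+\alpha(K)}\sin2\theta$. Its viscosity is $\Lambda$ for radial stretching and $\lambda$ for polar shear.

The proof combines the stream function and the Airy stress function into one complex function $\Psi$, which satisfies a Beltrami inequality of second order. For scalar viscosities an equation of this type appears in \cite{HL}. The decay then follows from an identity that relates the energy of $\Psi$ in an annulus to an action of the two boundary loops, together with a sharp inequality for the remainder. Working with power weights is the method of \cite{Ko}. Two further devices are taken from the recent work of J. Huang and J.-F. Zhu \cite{HZ} on autonomous first order Beltrami equations: averaging the weight over its center, and using a boundary term to control the resonant mode at the critical exponent.

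Theorem \ref{thm:stokes} gives an explicit exponent for generalized Newtonian fluids. For such fluids in the plane, $C^{1,a}$-regularity with some $a>0$ is known from \cite{KMS}.

\begin{cor}[Nonlinear flows]\label{cor:nonlinear}
Let $W\in C^2(\Sym_0)$ satisfy $\lambda\le D^2W\le\Lambda$, and let $(u,p)\in W^{1,2}_\loc\times L^2_\loc$ solve $\dv DW(e(u))=\nabla p$, $\dv u=0$. Then $u\in C^{1,\alpha(K)}_\loc$.
\end{cor}

The next result shows that the order $K^{-1/2}$ cannot be improved for a mixture of two isotropic fluids. We put $K':=(K+1)^2/(4K)$.

\begin{prop}[Scalar viscosities]\label{prop:scalar}
For every $a\in(\alpha(K'),1)$ there exist a measurable function $\mu:\R^2\to\{\lambda,\Lambda\}$ and a nonzero solution of \eqref{eq:stokes} with $A=\mu\operatorname{id}$ that is homogeneous of some degree in $(0,a)$.
\end{prop}

Hence the optimal exponent for scalar viscosities lies between $\alpha(K)$ and $\alpha(K')<2K^{-1/2}$. I do not determine its exact value.

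We now turn to compressible materials. An \emph{elasticity tensor} is a bounded measurable map $\CC$ from $\Omega$ to the self-adjoint endomorphisms of $\Sym$. We consider solutions $u\in W^{1,2}_\loc(\Omega,\R^2)$ of
\begin{equation}\label{eq:elast}
\dv\sigma=0,\qquad\sigma:=\CC e(u),
\end{equation}
under one of the following hypotheses.

\medskip
\noindent{\bf(S)} We have $\CC E\cdot E\ge\lambda|E^\circ|^2$ for all $E\in\Sym$, and $\CC E\cdot E\le\Lambda|E|^2$ for all $E\in\Sym_0$.

\smallskip
\noindent{\bf(E)} We have $\lambda|E|^2\le\CC E\cdot E\le\Lambda|E|^2$ for all $E\in\Sym$.
\medskip

Hypothesis (S) restricts only the shear stiffness, and allows any nonnegative bulk modulus.

\begin{thm}[Optimal decay under shear bounds]\label{thm:shear}
Let $\beta:=\sqrt K-\sqrt{K-1}$. There exists a constant $C$, depending only on $K$, such that under {\rm(S)} every solution of \eqref{eq:elast} satisfies
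\[\int_{B_r}\Big(|\nabla u|^2+\frac{|\sigma|^2}{\lambda\Lambda}\Big)\le C\Big(\frac rR\Big)^{2\beta}\int_{B_R}\Big(|\nabla u|^2+\frac{|\sigma|^2}{\lambda\Lambda}\Big),\qquad\forall\,0<r\le R,\ \overline{B_R}\subseteq\Omega.\]
In particular, $u\in C^{0,\beta}_\loc(\Omega)$. The field $u(x)=|x|^{\beta-1}x$ is a solution for some tensor satisfying {\rm(S)}.
\end{thm}

The example is of the type introduced by E. De Giorgi \cite{DG}. The estimate comes from the isoperimetric inequality for the symplectic action of loops in $\C^2$.

Under hypothesis (E), decay estimates in exterior domains were obtained by A. Ferone, R. Russo and A. Tartaglione \cite{FRT}. In view of \cite{PS} one might expect the optimal exponent to be $K^{-1/2}$. This is false, but only slightly so. For $0<a<1$ we define
\begin{equation}\label{eq:N}
\begin{split}
N(a)&:=\frac{\sqrt{81+144a^2+142a^4+16a^6+a^8}}{(1-a^2)(9-a^2)},\\
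\wt N(a)&:=\frac{\sqrt{81+46a^4+a^8}+8a^2}{(1-a^2)(9-a^2)}.
\end{split}
\end{equation}
Both functions increase strictly from $1$ to $\infty$. We define $\alpha_\pm$ by
\[N(\alpha_-)=\wt N(\alpha_+)=\frac{K+1}{K-1}.\]

\begin{thm}[Decay under two-sided bounds]\label{thm:elast}\
\begin{enui}
\item\label{elast:i} Under {\rm(E)}, every solution of \eqref{eq:elast} lies in $C^{0,a}_\loc(\Omega)$ for every $0<a<\alpha_-$.
\item\label{elast:ii} For some tensor satisfying {\rm(E)} there exists a nonzero solution that is homogeneous of degree $\alpha_+$.
\item\label{elast:iii} We have $\alpha_-\le\alpha_+\le1.02\,\alpha_-$ and $\alpha_+<K^{-1/2}$. Furthermore, $\sqrt K\alpha_\pm\to1$ as $K\to\infty$.
\end{enui}
\end{thm}

The exact exponent under (E) remains open.

\section{Weighted inequalities}\label{sec:weighted}

\subsection{Background}\label{subsec:back}
We identify $\R^2$ with $\C$, and write $z=re^{i\theta}=e^{t+i\theta}$. To $E\in\Sym$ we assign the pair
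\[(\tau,d):=\Big(\frac{E_{11}+E_{22}}2,\ \frac{E_{11}-E_{22}}2+iE_{12}\Big)\in\R\times\C .\]
Then $|E|^2=2\tau^2+2|d|^2$, and $\Sym_0$ corresponds to $\C$. For a complex valued function $u$ and a real valued function $\phi$ we have
\begin{equation}\label{eq:dict}
e(u)=(\re u_z,\,u_\bz),\qquad\cof D^2\phi=(2\phi_{z\bz},\,-2\phi_{\bz\bz}).
\end{equation}
Let $B$ be a disc. A field $\sigma\in L^2(B,\Sym)$ is divergence free iff $\sigma=\cof D^2\phi$ for some real $\phi\in W^{2,2}(B)$, the \emph{Airy function}. A field $u\in W^{1,2}(B,\C)$ is divergence free iff $u=2i\psi_\bz$ for some real $\psi\in W^{2,2}(B)$, the \emph{stream function}.

We will use the formulas
\begin{equation}\label{eq:polar}
\partial_z=\tfrac12e^{-t-i\theta}(\partial_t-i\partial_\theta),\qquad\partial_\bz=\tfrac12e^{-t+i\theta}(\partial_t+i\partial_\theta).
\end{equation}
For $b\in\R$ and a function $g=g(\theta)$ they give
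\begin{equation}\label{eq:homog}
(r^{1+b}g)_{\bz\bz}=\tfrac14r^{b-1}e^{2i\theta}\big(-g''-(1-b^2)g+2ibg'\big).
\end{equation}

Finally, we recall Morrey's Dirichlet growth theorem. If $0<a<1$ and $\int_{B_\rho(y)}|\nabla v|^2\le M^2\rho^{2a}$ for all centers $y$ in an open set and all small $\rho$, then $v$ is locally $C^{0,a}$ there, with local seminorms bounded by a multiple of $M$.

\subsection{Key Lemma}\label{subsec:key}
Let $0<a<1$ and $0<\varepsilon\le\frac14$. We denote by $w_\varepsilon(z)$ the mean value of $|z-\zeta|^{-2a}$ over $|\zeta|<\varepsilon$, and by $\|\cdot\|$ the norm of $L^2(\C,w_\varepsilon)$. The weight $w_\varepsilon$ is bounded, it is at most $16$ on $\{|z|\ge\frac12\}$, and it converges pointwise to $|z|^{-2a}$ as $\varepsilon\to0$. We define
\[k_a:=\frac{(1-a)(3-a)}{(1+a)(3+a)}.\]
This is a strictly decreasing function of $a$.

\begin{lemma}[Key Lemma]\label{le:key}
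Let $u\in W^{1,2}(\C,\C)$, $\Psi\in W^{2,2}(\C,\C)$ and $\phi\in W^{2,2}(\C,\R)$ have compact support. Then:
\begin{enui}
\item\label{key:i} $\|u_z\|\le\frac{1+a}{1-a}\|u_\bz\|$.
\item\label{key:ii} $k_a\|\Psi_{zz}\|\le\|\Psi_{\bz\bz}\|$.
\item\label{key:iii} $\|\cof D^2\phi\|\le N(a)\,\|\cof D^2\phi-e(u)\|$.
\end{enui}
\end{lemma}

\begin{proof}\setcounter{claim}{0}
Since $w_\varepsilon$ is bounded, we may assume that the three functions are smooth. The squared inequalities are linear in the weight, and $w_\varepsilon$ is an average of translates of $|z|^{-2a}$. Hence it suffices to prove them for the weight $|z|^{-2a}$.

For $h\in C^\infty_c(\C,\C)$, $n\in\Z$ and $\xi\in\R$ we put $s:=a+i\xi$ and
\[\wh h(n):=\int_\R\int_0^{2\pi}h(e^{t+i\theta})\,e^{(1-s)t-in\theta}\,d\theta\,dt .\]
By Plancherel's theorem,
\begin{equation}\label{eq:planch}
4\pi^2\int_\C|h|^2|z|^{-2a}=\sum_{n\in\Z}\int_\R|\wh h(n)|^2\,d\xi .
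\end{equation}
For $j\in\Z$ we define $m_j:=(s-j)/(s+j)$. Then
\begin{equation}\label{eq:m}
m_0=1,\qquad m_{-j}=\frac1{m_j},\qquad\frac{j-a}{j+a}\le|m_j|\le1\quad\text{for }j\ge1 .
\end{equation}

\begin{claim}\label{claim:mult}
For $f\in C^\infty_c(\C,\C)$ and $j\in\Z$ we have $\wh{f_\bz}(j+1)=m_j\,\wh{f_z}(j-1)$.
\end{claim}

\noindent{\bf Proof of Claim \ref{claim:mult}.} Since $0<a<1$, the function $e^{-at}(f-f(0))$ decays exponentially as $t\to\pm\infty$, together with its derivatives. Let $I:=\iint(f-f(0))e^{-st-ij\theta}\,d\theta\,dt$. Using \eqref{eq:polar} and integrating by parts, we get $\wh{f_z}(j-1)=\frac12(s+j)I$ and $\wh{f_\bz}(j+1)=\frac12(s-j)I$. This proves Claim \ref{claim:mult}.

\medskip
Statement (\ref{key:i}) follows from Claim \ref{claim:mult}, \eqref{eq:planch} and \eqref{eq:m}.

\medskip
{\bf We prove (\ref{key:ii}).} Applying Claim \ref{claim:mult} to $\Psi_\bz$ and $\Psi_z$, we obtain
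\begin{equation}\label{eq:second}
\wh{\Psi_{\bz\bz}}(n+2)=m_{n+1}\,\wh{\Psi_{z\bz}}(n),\qquad\wh{\Psi_{z\bz}}(n)=m_{n-1}\,\wh{\Psi_{zz}}(n-2).
\end{equation}
By \eqref{eq:m} we have $|m_{n-1}m_{n+1}|\ge1$ for $n\le0$, and
\begin{equation}\label{eq:prod}
|m_1m_3|\ge k_a,\qquad|m_{n-1}m_{n+1}|\ge\frac{(2-a)(4-a)}{(2+a)(4+a)}>k_a\quad\text{for }n\ne2 .
\end{equation}
Together with \eqref{eq:planch} this proves (\ref{key:ii}).

\medskip
{\bf We prove (\ref{key:iii}).} To a field $E=(\tau,d)$ we assign the vectors
\[\vec E(n):=\big(\sqrt2\,\wh\tau(n),\ \wh d(n+2),\ \wh{\bar d}(n-2)\big)\in\C^3 .\]
Then \eqref{eq:planch} holds with $|h|$ and $|\wh h(n)|$ replaced by $|E|$ and $|\vec E(n)|$. Let $\sigma:=\cof D^2\phi$ and $e:=e(u)$. We fix $n$ and $\xi$. By \eqref{eq:dict} and \eqref{eq:second}, $\vec\sigma(n)$ is a multiple of
\[\mathbf h:=\big(\sqrt2,\,-m_{n+1},\,-1/m_{n-1}\big).\]
Consider the linear form
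\[\ell(\mathbf v):=\sqrt2\,v_1-v_2/m_{n+1}-m_{n-1}v_3 .\]
We have $\ell(\mathbf h)=4$. The components of $e$ are $\tau=\frac12\big(u_z+(\bar u)_\bz\big)$, $d=u_\bz$ and $\bar d=(\bar u)_z$. Hence Claim \ref{claim:mult}, applied to $u$ and $\bar u$, gives $\ell(\vec e(n))=0$. It follows that
\[|\vec\sigma(n)|=\tfrac14|\mathbf h|\,\big|\ell\big(\vec\sigma(n)-\vec e(n)\big)\big|\le\tfrac14|\mathbf h|\,|\ell|\,\big|\vec\sigma(n)-\vec e(n)\big| .\]
Therefore (\ref{key:iii}) is a consequence of the next claim.

\begin{claim}\label{claim:N}
We have $|\mathbf h|\,|\ell|\le4N(a)$.
\end{claim}

\noindent{\bf Proof of Claim \ref{claim:N}.} With $x:=|m_{n-1}|^{-2}$ and $y:=|m_{n+1}|^{-2}$ we have
\[|\mathbf h|^2|\ell|^2=F(x,y):=(2+x+1/y)(2+y+1/x).\]
This value is unchanged if $n$ is replaced by $-n$, so we may assume that $n\ge0$. The function $F$ is symmetric. It is nondecreasing in each variable on $[1,\infty)^2$, since
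\[\partial_xF=2+y-(2+1/y)/x^2\ge0\]
there. We put $q_j:=(j+a)^2/(j-a)^2$. Expanding, we find
\[2+q_1+\frac1{q_3}=\frac{4(9-6a+10a^2+2a^3+a^4)}{(1-a)^2(3+a)^2},\]
and $2+q_3+1/q_1$ is the same expression with $-a$ in place of $a$. Thus $F(q_1,q_3)=16N(a)^2$.

If $n\ge2$ then $1\le x\le q_1$ and $1\le y\le q_3$, by \eqref{eq:m}. If $n=1$ then $x=1$ and $1\le y\le q_1$. In both cases $F(x,y)\le F(q_1,q_3)$. If $n=0$ then $x=1/y$ and $1\le y\le q_1$, so that
\[F(x,y)=\frac{4(1+y)^2}y\le16\Big(\frac{1+a^2}{1-a^2}\Big)^2\le16N(a)^2 .\]
The last step is Lemma \ref{le:N}(\ref{N:i}) of Appendix \ref{sec:N}. This proves Claim \ref{claim:N}, and hence Lemma \ref{le:key}.
\end{proof}

\section{The Stokes system}\label{sec:stokes}

In this section $\alpha:=\alpha(K)$ and
\[k:=\frac{\sqrt K-1}{\sqrt K+1}.\]
The equation $3+\alpha^2=4\alpha\sqrt K$ says exactly that $k=k_\alpha$. Discs are centered at $0$ unless a center is indicated. We study functions $\Psi\in W^{2,2}(B_1,\C)$ that satisfy
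\begin{equation}\label{eq:beltrami}
|\Psi_{\bz\bz}|\le k|\Psi_{zz}|\qquad\text{almost everywhere.}
\end{equation}

\subsection{Energy action identity and subcritical decay}\label{subsec:action}
Let $\Psi\in W^{2,2}(B_1,\C)$ and $0<a\le\alpha$. For $t<0$ we expand
\[e^{-(1+a)t}\,\Psi(e^{t+i\theta})=\sum_{n\in\Z}v_n(t)e^{in\theta}.\]
For $c\in\R$ and a function $v$ of $t$ we put
\[b_c(v):=2c|v'|^2+2(c^2-1)\re(v'\bar v)+2c(c^2-1)|v|^2 .\]
We define the \emph{action} and the \emph{remainder} of $\Psi$ by
\begin{align}
\A_a(t)&:=\sum_{n\in\Z}\big(k^2b_{a+n}(v_n)-b_{a-n}(v_n)\big)(t),\label{eq:action}\\
\D_a(t)&:=\sum_{n\in\Z}\big((1-k^2)|v_n''|^2+\gamma_n|v_n'|^2+\delta_n|v_n|^2\big)(t),\nonumber
\end{align}
where
\begin{align*}
\gamma_n&:=2\big((a-n)^2+1\big)-2k^2\big((a+n)^2+1\big),\\
\delta_n&:=\big((a-n)^2-1\big)^2-k^2\big((a+n)^2-1\big)^2 .
\end{align*}
For the limiting values $a=0$, $k=1$, the sum \eqref{eq:action} is a constant multiple of the symplectic action of the loop $(\Psi_z,\Psi_\bz)$ in $\C^2$. This explains the name.

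We abbreviate $\langle n\rangle:=1+|n|$ and
\[I_n(t):=\int_{t-1}^t\big(|v_n''|^2+\langle n\rangle^2|v_n'|^2+\langle n\rangle^4|v_n|^2\big).\]
By \eqref{eq:polar} and Parseval's identity,
\begin{equation}\label{eq:equiv}
\sum_{n}I_n(t)\ \asymp\ \int_{e^{t-1}<|z|<e^t}|z|^{-2a}\Big(|D^2\Psi|^2+\frac{|\nabla\Psi|^2}{|z|^2}+\frac{|\Psi|^2}{|z|^4}\Big),
\end{equation}
with absolute constants. The one-dimensional trace inequality gives $\langle n\rangle|v_n'(t)|^2+\langle n\rangle^3|v_n(t)|^2\le CI_n(t)$. Hence
\begin{equation}\label{eq:trace}
\big|k^2b_{a+n}(v_n)-b_{a-n}(v_n)\big|(t)\le CI_n(t).
\end{equation}
In particular, the sum \eqref{eq:action} converges for every $t<0$. For fixed $\Psi$ and $t$ it depends continuously on $a$, by dominated convergence.

\begin{prop}[Energy action identity]\label{prop:identity}
For $t_-\le t_+<0$ we have
\[\A_a(t_+)-\A_a(t_-)=\int_{t_-}^{t_+}\D_a\,dt+\frac8\pi\int_{e^{t_-}<|z|<e^{t_+}}|z|^{-2a}\big(k^2|\Psi_{zz}|^2-|\Psi_{\bz\bz}|^2\big).\]
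\end{prop}

\begin{proof}
Let $L_cv:=v''+2cv'+(c^2-1)v$. By \eqref{eq:polar},
\[4r^{1-a}\Psi_{zz}=\sum_n(L_{a+n}v_n)e^{i(n-2)\theta},\qquad4r^{1-a}\Psi_{\bz\bz}=\sum_n(L_{a-n}v_n)e^{i(n+2)\theta}.\]
Furthermore,
\[|L_cv|^2=|v''|^2+2(c^2+1)|v'|^2+(c^2-1)^2|v|^2+\frac d{dt}b_c(v).\]
We integrate $k^2|L_{a+n}v_n|^2-|L_{a-n}v_n|^2$ over $[t_-,t_+]$ and sum over $n$. The identity then follows from Parseval's theorem.
\end{proof}

The next lemma is the sharp inequality behind Theorem \ref{thm:stokes}. At the exponent $\alpha$ exactly one coefficient of the remainder vanishes, namely $\delta_2$.

\begin{lemma}[Positivity of the remainder]\label{le:D}
For $0<a\le\alpha$ we have $\D_a\ge0$. For $a=\alpha$ there exists $c>0$, depending only on $K$, such that
\[\int_{t-1}^t\D_\alpha\ge c\sum_{n\ne2}I_n(t)+c\int_{t-1}^t\big(|v_2''|^2+|v_2'|^2\big),\qquad\forall t<0.\]
\end{lemma}

\begin{proof}
With $m_j$ as in the proof of Lemma \ref{le:key}, we have
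\begin{align*}
\gamma_n&=2\big((a+n)^2+1\big)\big(|m_n|^2-k^2\big)\big|_{\xi=1},\\
\delta_n&=\big((a+n)^2-1\big)^2\big(|m_{n-1}m_{n+1}|^2-k^2\big)\big|_{\xi=0}.
\end{align*}
By \eqref{eq:m} we have $|m_n|\ge\frac{1-a}{1+a}>k_a\ge k$. Hence $\gamma_n\ge c\langle n\rangle^2$. By \eqref{eq:prod} we have $\delta_2\ge0$. Since $a\notin\Z$, the same inequalities give $\delta_n\ge c\langle n\rangle^4$ for $n\ne2$.
\end{proof}

To show that the action is nonnegative we need a preliminary estimate below the critical exponent.

\begin{lemma}[Subcritical decay]\label{le:sub}
Let $0<a<\alpha$. There exists $C=C(a,K)$ such that every $\Psi\in W^{2,2}(B_1,\C)$ satisfying \eqref{eq:beltrami} obeys
\[\int_{B_{1/2}}|z|^{-2a}|D^2\Psi|^2+\|\Psi\|_{C^{1,a}(B_{1/4})}^2\le C\|\Psi\|^2_{W^{2,2}(B_1)}.\]
\end{lemma}

\begin{proof}
We choose $\eta\in C^\infty_c(B_1)$ equal to $1$ on $B_{1/2}$, and put $\wt\Psi:=\eta\Psi$ and $M:=\|\Psi\|^2_{W^{2,2}(B_1)}$. By Lemma \ref{le:key}(\ref{key:ii}), inequality \eqref{eq:beltrami} on $B_{1/2}$, and the bound on $w_\varepsilon$ outside $B_{1/2}$,
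\[k_a^2\|\wt\Psi_{zz}\|^2\le\|\wt\Psi_{\bz\bz}\|^2\le k^2\|\wt\Psi_{zz}\|^2+CM .\]
All terms are finite and $k_a>k$. Hence $\|\wt\Psi_{zz}\|^2+\|\wt\Psi_{\bz\bz}\|^2\le CM$. Lemma \ref{le:key}(\ref{key:i}) with $u:=\wt\Psi_\bz$ gives the same bound for $\wt\Psi_{z\bz}$. The constants do not depend on $\varepsilon$, so the integral estimate follows from Fatou's lemma.

Applying this estimate on the discs $B_{1/2}(y)$ with $y\in B_{1/2}$, we obtain $\int_{B_\rho(y)}|D^2\Psi|^2\le CM\rho^{2a}$ for $\rho\le\frac14$. Morrey's theorem now gives the bound in $C^{1,a}(B_{1/4})$.
\end{proof}

\subsection{Proof of optimal decay}\label{subsec:proof}
Theorem \ref{thm:stokes} will follow from the next proposition.

\begin{prop}[Optimal decay for the Beltrami inequality]\label{prop:beltrami}
There exists $C=C(K)$ such that every $\Psi\in W^{2,2}(B_1,\C)$ satisfying \eqref{eq:beltrami} obeys
\[\int_{B_r}|D^2\Psi|^2\le Cr^{2\alpha}\|\Psi\|^2_{W^{2,2}(B_1)},\qquad\forall\,0<r\le1 .\]
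\end{prop}

\begin{proof}\setcounter{claim}{0}
We subtract from $\Psi$ its first order Taylor polynomial at $0$. By Lemma \ref{le:sub} with $a=\alpha/2$, this increases $M:=\|\Psi\|^2_{W^{2,2}(B_1)}$ at most by a factor depending on $K$. So we may assume that $\Psi(0)=0$ and $\nabla\Psi(0)=0$. Proposition \ref{prop:identity}, inequality \eqref{eq:beltrami} and Lemma \ref{le:D} imply that
\begin{equation}\label{eq:mono}
\A_a(t_+)-\A_a(t_-)\ge\int_{t_-}^{t_+}\D_a\ge0,\qquad\forall\,t_-\le t_+<0,\ 0<a\le\alpha .
\end{equation}

\begin{claim}\label{claim:sign}
We have $\A_\alpha(t)\ge0$ for every $t<0$.
\end{claim}

\noindent{\bf Proof of Claim \ref{claim:sign}.} Let $0<a<a'<\alpha$. By Lemma \ref{le:sub} with exponent $a'$, the right hand side of \eqref{eq:equiv} is $O(e^{2(a'-a)t})$ as $t\to-\infty$. Hence $\A_a(t)\to0$ as $t\to-\infty$, by \eqref{eq:trace}. Now \eqref{eq:mono} gives $\A_a(t)\ge0$ for every $t$. Letting $a\to\alpha$ at fixed $t$, we obtain Claim \ref{claim:sign}.

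\medskip
From now on $a:=\alpha$. By \eqref{eq:equiv} and \eqref{eq:trace} we have $\A_\alpha(-1)\le CM$. Combining this with \eqref{eq:mono} and Claim \ref{claim:sign}, we get
\begin{equation}\label{eq:bounds}
\int_{-\infty}^{-1}\D_\alpha\le CM,\qquad\A_\alpha(t)\le CM\quad\forall t\le-1 .
\end{equation}

\begin{claim}\label{claim:v2}
We have $|v_2(t)|^2\le CM$ for every $t\le-1$.
\end{claim}

\noindent{\bf Proof of Claim \ref{claim:v2}.} By Lemma \ref{le:D}, \eqref{eq:bounds} and the trace inequality for $v_2'$,
\begin{equation}\label{eq:rest}
\sum_{n\ne2}I_n(t)+|v_2'(t)|^2\le CM,\qquad\forall t\le-1 .
\end{equation}
By \eqref{eq:trace}, the terms with $n\ne2$ therefore contribute at most $CM$ in absolute value to $\A_\alpha(t)$. Using \eqref{eq:bounds} again, it follows that
\[\big(k^2b_{\alpha+2}(v_2)-b_{\alpha-2}(v_2)\big)(t)\le CM .\]
In this quadratic form in $(v_2,v_2')$ the coefficient of $|v_2|^2$ is
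\[2k^2(2+\alpha)\big((2+\alpha)^2-1\big)+2(2-\alpha)\big((2-\alpha)^2-1\big).\]
It is positive, because $\alpha<1$. Hence Claim \ref{claim:v2} follows from Young's inequality and the bound on $v_2'$ in \eqref{eq:rest}.

\medskip
Claim \ref{claim:v2}, Lemma \ref{le:D} and \eqref{eq:bounds} imply that $\sum_nI_n(t)\le CM$ for $t\le-1$. By \eqref{eq:equiv} this means that
\[\int_{e^{t-1}<|z|<e^t}|D^2\Psi|^2\le CMe^{2\alpha t},\qquad\forall t\le-1.\]
Summing over $t=\log r,\,\log r-1,\dots$ gives the assertion for $r\le e^{-1}$. For larger $r$ it is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stokes}]
Dividing $A$ and $p$ by $\sqrt{\lambda\Lambda}$, we may assume that $\lambda=K^{-1/2}$ and $\Lambda=K^{1/2}$.

\medskip
{\bf We prove (\ref{stokes:i}).} By translation and scaling we may assume that $B_R=B_1$. We normalize $p$ to have mean zero on $B_1$. Then $\|p\|_{L^2(B_1)}\le C\|\nabla u\|_{L^2(B_1)}$, by \eqref{eq:stokes} and the inequality of Ne\v cas. Let $\phi$ be an Airy function of the stress $Ae(u)-p\operatorname{id}$, let $\psi$ be a stream function of $u$, and put
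\[\Psi:=\phi+i\psi .\]
After subtracting an affine function from $\Psi$, Poincar\'e's inequality gives $\|\Psi\|_{W^{2,2}(B_1)}\le C\|\nabla u\|_{L^2(B_1)}$.

Let $d$ and $S$ be the complex numbers that correspond to $e(u)$ and $Ae(u)$. By \eqref{eq:dict} we have $d=2i\psi_{\bz\bz}$ and $S=-2\phi_{\bz\bz}$. Since $\phi$ and $\psi$ are real, it follows that
\[2\Psi_{\bz\bz}=d-S,\qquad2\overline{\Psi_{zz}}=-(d+S).\]
Every eigenvalue $\nu$ of $A$ satisfies $|\nu-1|\le k(\nu+1)$. Hence $|S-d|\le k|S+d|$, which is \eqref{eq:beltrami}. Since $|\nabla u|=|D^2\psi|\le|D^2\Psi|$, Proposition \ref{prop:beltrami} implies \eqref{eq:decay}. H\"older continuity follows from Morrey's theorem.

\medskip
{\bf We prove (\ref{stokes:ii}).} We define
\[\psi:=r^{1+\alpha}\sin2\theta,\qquad\phi:=r^{1+\alpha}\cos2\theta,\qquad u:=2i\psi_\bz .\]
Both potentials lie in $W^{2,2}_\loc(\R^2)$. By \eqref{eq:homog}, the strain of $u$ and the trace-free part of $\cof D^2\phi$ are
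\begin{align*}
d&=\tfrac12r^{\alpha-1}e^{2i\theta}\big(-4\alpha\cos2\theta+i(3+\alpha^2)\sin2\theta\big),\\
S&=\tfrac12r^{\alpha-1}e^{2i\theta}\big(-(3+\alpha^2)\cos2\theta+4i\alpha\sin2\theta\big).
\end{align*}
Let $A(re^{i\theta})$ be multiplication by $K^{1/2}$ on the line $e^{2i\theta}\R$, and by $K^{-1/2}$ on the orthogonal line. Since $3+\alpha^2=4\alpha\sqrt K$, we have $S=Ad$. The field $\cof D^2\phi$ is divergence free. Hence $u$ solves \eqref{eq:stokes} with $p:=-\frac12\Delta\phi$. This completes the proof of Theorem \ref{thm:stokes}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nonlinear}]
For small $h\in\R^2\setminus\{0\}$, the difference quotient $u^h:=(u(\cdot+h)-u)/|h|$ solves \eqref{eq:stokes} with the viscosity
\[A^h:=\int_0^1D^2W\big((1-\nu)\,e(u)+\nu\,e(u)(\cdot+h)\big)\,d\nu .\]
The fields $u^h$ are bounded in $L^2_\loc$. By the Caccioppoli inequality for the Stokes system (see \cite{GM}) they are bounded in $W^{1,2}_\loc$. Inequality \eqref{eq:decay} and Morrey's theorem then bound them in $C^{0,\alpha}_\loc$. The corollary follows by letting $h\to0$.
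\end{proof}

\subsection{Scalar viscosities}\label{subsec:scalar}

\begin{proof}[Proof of Proposition \ref{prop:scalar}]\setcounter{claim}{0}
Let $\mu=\mu(\theta)$ be $\pi$-periodic with values in $\{\lambda,\Lambda\}$. For $b\in[0,1)$ and real functions $g,h\in W^{2,2}(\R/2\pi\Z)$ we define
\[Q_b(g,h):=\int_0^{2\pi}\mu\Big(\big(g''+(1-b^2)g\big)\big(h''+(1-b^2)h\big)-4b^2g'h'\Big)\,d\theta .\]
Let $X$ be the subspace of $\pi$-periodic functions.

\begin{claim}\label{claim:sol}
Let $0<b<1$, and let $g\in X$ satisfy $Q_b(g,\cdot)=0$ on $X$. Then $u:=2i(r^{1+b}g)_\bz$ solves \eqref{eq:stokes} on $\R^2$ with $A=\mu\operatorname{id}$.
\end{claim}

\noindent{\bf Proof of Claim \ref{claim:sol}.} By periodicity, $Q_b(g,h)=0$ also if $h(\cdot+\pi)=-h$, and hence for every $h$. For real $\chi\in C^\infty_c(\R^2)$ we put
\[T(\chi):=\int\mu\re\big((r^{1+b}g)_{\bz\bz}\,\overline{\chi_{\bz\bz}}\big).\]
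By de Rham's theorem it suffices to show that $T=0$.

Suppose first that $\chi$ vanishes near $0$, and write $\chi=r^{1-b}\wt h(t,\theta)$. In $T(\chi)$ the terms that contain a $t$-derivative of $\wt h$ integrate to zero. By \eqref{eq:homog} the remaining terms add up to $\frac1{16}Q_b\big(g,\int\wt h\,dt\big)=0$.

If only $\chi(0)=0$, then cutting $\chi$ off in $B_\rho$ changes $T(\chi)$ by $O(\rho^b)$. So again $T(\chi)=0$. It follows that $T$ is a multiple of the evaluation at $0$. Since $T(\chi(\rho\,\cdot))=\rho^{1-b}T(\chi)$ and $b\ne1$, this multiple vanishes. This proves Claim \ref{claim:sol}.

\begin{claim}\label{claim:neg}
For a suitable choice of $\mu$ there exists $g\in X$ with $Q_a(g,g)<0$.
\end{claim}

\noindent{\bf Proof of Claim \ref{claim:neg}.} Let $\mu_j$ equal $\lambda$ and $\Lambda$ on alternating intervals of length $\pi/(2j)$. Let $\mu_+$ and $\mu_-$ be the arithmetic and harmonic means of $\lambda$ and $\Lambda$. Then $\mu_+/\mu_-=K'$. Since $0<1-a^2<1$, there exists a unique $g_j\in X$ such that
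\[g_j''+(1-a^2)g_j=-(3+a^2)\frac{\mu_-}{\mu_j}\sin2\theta .\]
As $j\to\infty$, we have $\mu_j\rightharpoonup\mu_+$ and $\mu_-/\mu_j\rightharpoonup1$. Hence $g_j\to\sin2\theta$ weakly in $W^{2,2}$ and strongly in $W^{1,2}$. For $\mu=\mu_j$ we therefore get
\[Q_a(g_j,g_j)\to\pi\big(\mu_-(3+a^2)^2-16a^2\mu_+\big).\]
The limit is negative, because $\alpha(K')<a<1$. This proves Claim \ref{claim:neg}.

\medskip
We fix $\mu$ as in Claim \ref{claim:neg}. Uniformly in $b$ we have
\[Q_b(g,g)\ge c\|g\|^2_{W^{2,2}}-C\|g\|_{L^2}^2 .\]
Hence the minimum of $Q_b(g,g)$ over all $g\in X$ with $\|g\|_{L^2}=1$ is attained, and it is continuous in $b$. It is positive for $b=0$, since $g''+g=0$ has no nonzero $\pi$-periodic solution. It is negative for $b=a$. So it vanishes for some $b\in(0,a)$, and the corresponding minimizer satisfies the hypothesis of Claim \ref{claim:sol}. Proposition \ref{prop:scalar} follows.
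\end{proof}

\section{Plane elasticity}\label{sec:elast}

\subsection{Proof of optimal decay under shear bounds}

\begin{proof}[Proof of Theorem \ref{thm:shear}]\setcounter{claim}{0}
We may assume that $\lambda=K^{-1/2}$ and $\Lambda=K^{1/2}$. With $k$ as in Section \ref{sec:stokes} we have
\[\beta=\frac{1-\sqrt k}{1+\sqrt k}.\]
Let $\phi$ be an Airy function of $\sigma$ on $B_R$, and write $\sigma=(\varpi,S)$ and $e:=e(u)=(\tau,d)$. We define
\[f:=2\phi_\bz+u,\qquad g:=2\phi_\bz-u,\qquad G:=(f,\sqrt k\,\bar g):B_R\to\C^2 .\]

\begin{claim}\label{claim:G}
We have $|G_\bz|\le\sqrt k\,|G_z|$.
\end{claim}

\noindent{\bf Proof of Claim \ref{claim:G}.} By (S), the operator $\mathsf BE:=\CC E-\lambda E^\circ$ is nonnegative, and $\mathsf BE\cdot E\le(\Lambda-\lambda)|E|^2$ on $\Sym_0$. The Cauchy--Schwarz inequality for $\mathsf B$ gives $|(\mathsf Be)^\circ|^2\le(\Lambda-\lambda)\mathsf Be\cdot e$. Since $\lambda\Lambda=1$, this can be written as
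\begin{equation}\label{eq:point}
|S|^2+|d|^2-(\Lambda+\lambda)\re(S\bar d)\le(\Lambda-\lambda)\varpi\tau .
\end{equation}
By \eqref{eq:dict} we have
\[f_\bz=d-S,\qquad g_\bz=-(d+S),\qquad|f_z|^2-|g_z|^2=4\varpi\tau .\]
Furthermore, $\Lambda+\lambda-2=k^2(\Lambda+\lambda+2)$ and $\Lambda-\lambda=k(\Lambda+\lambda+2)$. Hence \eqref{eq:point} is equivalent to
\[|f_\bz|^2-k^2|g_\bz|^2\le k\big(|f_z|^2-|g_z|^2\big).\]
This is the assertion of Claim \ref{claim:G}.

\medskip
Let $J:=|G_z|^2-|G_\bz|^2$ and $\mathcal E(r):=\int_{B_r}J$. By Claim \ref{claim:G}, $J$ is comparable to $|\nabla G|^2$, and thus to $|\nabla u|^2+|\sigma|^2$, with constants depending only on $K$. For almost every $r$, Stokes' theorem identifies $\mathcal E(r)$ with the symplectic area enclosed by the loop $G(re^{i\theta})=\sum_nc_ne^{in\theta}$. Therefore
\[\mathcal E(r)=\pi\sum_nn|c_n|^2\le\frac12\int_0^{2\pi}|\partial_\theta G|^2\,d\theta\le\frac{r^2}{2\beta}\int_0^{2\pi}J\,d\theta=\frac r{2\beta}\,\mathcal E'(r).\]
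In the third step we used $|\partial_\theta G|\le r(|G_z|+|G_\bz|)$ and Claim \ref{claim:G}. It follows that $r^{-2\beta}\mathcal E(r)$ is nondecreasing. This proves the estimate, and Morrey's theorem gives H\"older continuity.

For the example let $u:=r^{\beta-1}z$ and $\phi:=r^{1+\beta}/(1+\beta)$. Then $2\phi_\bz=u$. Hence $e(u)=(\tau,d)$ satisfies $|d|^2=k\tau^2$, and $\sigma:=\cof D^2\phi$ equals $(\tau,-d)$. We put $\Xi:=\sigma-\lambda e(u)^\circ$. A short calculation gives
\[\Xi\cdot e(u)=2|d|^2\Big(\frac1k-1-\lambda\Big)>0,\qquad\frac{|\Xi^\circ|^2}{\Xi\cdot e(u)}=\frac{(1+\lambda)^2}{1/k-1-\lambda}=\Lambda-\lambda .\]
Hence
\[\CC E:=\lambda E^\circ+\frac{\Xi\cdot E}{\Xi\cdot e(u)}\,\Xi\]
is a bounded tensor that satisfies (S), and $\CC e(u)=\sigma$. This completes the proof of Theorem \ref{thm:shear}.
\end{proof}

\subsection{Proof of decay under two-sided bounds}

\begin{proof}[Proof of Theorem \ref{thm:elast}]
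We put $\kappa:=(K-1)/(K+1)$. After multiplying $\CC$ by a constant, (E) says that the spectrum of $\CC^{-1}$ lies in $[1-\kappa,1+\kappa]$.

\medskip
{\bf We prove (\ref{elast:i}).} Let $0<a<\alpha_-$, so that $\kappa N(a)<1$. Assume that $\overline{B_1}\subseteq\Omega$, and let $M:=\int_{B_1}|\nabla u|^2$. We normalize $u$ and an Airy function $\phi$ of $\sigma$ such that $\|u\|^2_{W^{1,2}(B_1)}+\|\phi\|^2_{W^{2,2}(B_1)}\le CM$. With $\eta$ as in the proof of Lemma \ref{le:sub}, we put
\[\wt\sigma:=\cof D^2(\eta\phi),\qquad\wt e:=e(\eta u).\]
On $B_{1/2}$ we have $|\wt\sigma-\wt e|\le\kappa|\wt\sigma|$. Hence Lemma \ref{le:key}(\ref{key:iii}) gives
\[N(a)^{-2}\|\wt\sigma\|^2\le\|\wt\sigma-\wt e\|^2\le\kappa^2\|\wt\sigma\|^2+CM .\]
It follows that $\|\wt\sigma\|^2+\|\wt e\|^2\le CM$. Since $|(\eta u)_\bz|\le|\wt e|$, Lemma \ref{le:key}(\ref{key:i}) implies that $\|\nabla(\eta u)\|^2\le CM$. Letting $\varepsilon\to0$, we get
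\[\int_{B_r}|\nabla u|^2\le CMr^{2a},\qquad\forall r\le\tfrac12 .\]
Statement (\ref{elast:i}) follows by translation, scaling and Morrey's theorem.

\medskip
{\bf We prove (\ref{elast:ii}).} Let $a:=\alpha_+$. For $x\in\R^2$ and $y\in\R$ we denote by $[x;y]$ the tensor field whose components in the orthonormal polar frame are
\[(E_{rr},E_{\theta\theta})=r^{a-1}\cos2\theta\;x,\qquad E_{r\theta}=r^{a-1}\sin2\theta\;y .\]
Consider the vectors
\[h:=\big(a-3,\ a(1+a)\big),\qquad h':=\big(-a-3,\ -a(1-a)\big).\]
They satisfy
\[h\cdot h'=9-2a^2+a^4,\qquad|h|\,|h'|=\sqrt{81+46a^4+a^8}.\]
The Airy function $r^{1+a}\cos2\theta$ has the stress $\sigma=[h;2a]$. The vector field with polar components $r^a(U\cos2\theta,V\sin2\theta)$, where $U,V\in\R$, has the strain
\[\big[(aU,\ U+2V);\ \tfrac12(a-1)V-U\big].\]
These strains fill the plane $\{[x;y]\,|\,h'\cdot x=4ay\}$.

Let $\mathcal R$ be an orthogonal reflection of $\R^2$ that maps $h/|h|$ to $h'/|h'|$. We let $\CC^{-1}$ act on $(E_{rr},E_{\theta\theta})$ by $\operatorname{id}-\kappa\mathcal R$, and on $E_{r\theta}$ by the factor $1+\kappa$. This operator is self-adjoint, with eigenvalues $1\pm\kappa$. The field $\CC^{-1}\sigma$ lies in the above plane iff
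\[h\cdot h'-\kappa|h|\,|h'|=8a^2(1+\kappa).\]
This equation is equivalent to $\kappa\wt N(a)=1$, and hence it holds. So $\CC^{-1}\sigma=e(u)$ for a nonzero field $u$ that is homogeneous of degree $a$. This proves (\ref{elast:ii}).

\medskip
{\bf We prove (\ref{elast:iii}).} Lemma \ref{le:N}(\ref{N:i}) gives $\alpha_-\le\alpha_+$ and $\wt N(K^{-1/2})>(K+1)/(K-1)$. Thus $\alpha_+<K^{-1/2}$. By parts (\ref{N:iii}) and (\ref{N:ii}) of that lemma,
\[\frac{\alpha_+^2}{\alpha_-^2}\le\frac{\wt N(\alpha_+)-1}{\wt N(\alpha_-)-1}=\frac{N(\alpha_-)-1}{\wt N(\alpha_-)-1}\le1+\frac8{225}<1.02^2 .\]
Finally, both $N(a)$ and $\wt N(a)$ equal $1+2a^2+O(a^4)$ as $a\to0$. This implies the last assertion and completes the proof of Theorem \ref{thm:elast}.
\end{proof}

\appendix
\section{Inequalities for the functions $N$ and $\wt N$}\label{sec:N}

\begin{lemma}\label{le:N}
The functions defined in \eqref{eq:N} have the following properties on $(0,1)$.
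\begin{enui}
\item\label{N:i} $\frac{1+a^2}{1-a^2}<\wt N(a)\le N(a)$.
\item\label{N:ii} $N(a)-1\le\big(1+\frac8{225}\big)\big(\wt N(a)-1\big)$.
\item\label{N:iii} The function $a\mapsto(\wt N(a)-1)/a^2$ is increasing.
\end{enui}
\end{lemma}

\begin{proof}
We put $b:=a^2$ and $R:=\sqrt{81+46b^2+b^4}$, and denote by $P$ the numerator of $N(a)$. Squaring, we check that
\begin{equation}\label{eq:R}
9+2b^2\le R\le9+2b+b^2 .
\end{equation}
Furthermore,
\begin{equation}\label{eq:P}
P^2-(R+8b)^2=16b\,(9+2b+b^2-R).
\end{equation}
Hence $P\ge R+8b>9+8b-b^2=(1+b)(9-b)$. This proves (\ref{N:i}).

By \eqref{eq:R}, \eqref{eq:P} and the inequality $25b^2-34b+18\ge0$,
\[P-(R+8b)\le\frac{16b^2(2-b)}{18+16b}\le\frac{16b}{25}.\]
On the other hand,
\begin{equation}\label{eq:Nminus}
(1-b)(9-b)\big(\wt N(a)-1\big)=R-9+18b-b^2\ge18b .
\end{equation}
These two estimates imply (\ref{N:ii}).

The function $R$ is the Euclidean norm of $(9,\sqrt{46}\,b,b^2)$, whose entries are nonnegative and convex in $b$. So $R$ is convex, and $(R-9)/b$ is increasing. The functions $(18-b)/(9-b)$, $1/(9-b)$ and $1/(1-b)$ are increasing as well. Hence (\ref{N:iii}) follows from the equality in \eqref{eq:Nminus}.
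\end{proof}

\end{document}
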